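\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Notation}[Theorem]{Notation}
\newtheorem{Remark}[Theorem]{Remark}

\def\Aut{\mathrm{Aut}}   \def\Out{\mathrm{Out}}
\def\Der{\mathrm{Der}}   \def\End{\mathrm{End}}
\def\Hom{\mathrm{Hom}}   \def\Id{\mathrm{Id}}

\title{Derivations and noninner automorphisms of order $p$\\
of finite $p$-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
By describing the derivations which come from inner automorphisms in
terms of a Bockstein homomorphism, we show that every nonabelian finite
$p$-group has a noninner automorphism of order $p$. This proves a
conjecture of Berkovich from 1973. The result holds for all primes,
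including $p=2$, and the automorphism can be chosen to fix the centre
elementwise.
\end{abstract}

\section{Introduction}

We fix a prime $p$ and write $k$ for the field with $p$ elements. All
groups and modules are finite. Let $G$ be a $p$-group and let $N$ be an
elementary abelian normal subgroup of $G$, viewed as a $kG$-module via
conjugation. An automorphism $\alpha$ of $G$ which induces the identity
on $G/N$ has the form $\alpha(g)=\delta(g)g$ for a derivation
$\delta : G\to N$. If $\delta$ is nonzero and vanishes on $N$, then
$\alpha$ has order $p$. Using this link with cohomology, for abelian
normal subgroups of arbitrary exponent, Gasch\"utz \cite{Ga1,Ga2} proved
that a nonabelian $p$-group has a noninner automorphism whose order is a
power of $p$. Schmid \cite{Sch1} showed that there is one which fixes
the centre elementwise. Berkovich \cite[Problem 4.13]{Kour} conjectured
that every nonabelian $p$-group has a noninner automorphism of order
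exactly $p$.

The conjecture is known for groups of class $2$ by Liebeck \cite{Lie}
and Abdollahi \cite{Ab1}, for groups of class $3$ \cite{AGW}, for
regular groups \cite{Sch2,DS}, for groups satisfying
$C_G(Z(\Phi(G)))\neq\Phi(G)$ \cite{DS}, for groups with $G/Z(G)$
powerful \cite{Ab2}, for groups of coclass $2$ \cite{AGGRW}, and for
groups of coclass $3$ if $p\neq 3$ \cite{RLY}. In several of these cases
the automorphism can be chosen to fix the centre \cite{AG,AGGRW}. We
show that this stronger conclusion holds in general.

\begin{Theorem} \label{main}
Let $G$ be a nonabelian finite $p$-group. Then $G$ has a noninner
automorphism $\alpha$ of order $p$ which fixes every element of $Z(G)$.
If $p$ is odd and $N$ is maximal among the elementary abelian normal
subgroups of $G$, then $\alpha$ can be chosen in such a way that it also
induces the identity on $G/N$.
\end{Theorem}

The approach has a parallel in Linckelmann's work \cite{Lin} on integrable
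derivations. There, an automorphism of an algebra $A$ over a complete
discrete valuation ring which is congruent to the identity modulo
$\pi^r$ determines a class in $HH^1(A/\pi^rA)$. This class is zero for
inner automorphisms provided that $Z(A)\to Z(A/\pi^rA)$ is surjective,
and the failure of surjectivity is measured by a Bockstein homomorphism.
Here $A\to A/\pi^rA$ corresponds to $G\to G/N$, with $N$ as in the theorem.
Central elements of $G/N$ need not lift to central elements of $G$, and
the resulting Bockstein homomorphism accounts exactly for the classes in
$H^1(G/N,N)$ which come from inner automorphisms. The $p$-th power map,
which takes the place of multiplication by $\pi^r$, shows for odd $p$
that these classes form a space of dimension at most $\dim H^0(G/N,N)$.

The main point is that an inequality $\dim H^1\leq\dim H^0$ passes to
all subgroups, and hence forces every subgroup acting trivially to be
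cyclic. This observation, with a modification for $p=2$, leaves three
configurations, listed in Theorem \ref{three}. In \S\ref{construct} we
construct the required automorphism in each of them.

\begin{Remark}
The use of free modules goes back to \cite{Ga1}, and comparing the
number of derivations with the number of inner automorphisms is a
standard tool for this problem; see for instance \cite{DS,Ab2}. We also
recall an arXiv preprint by W.~Xu announcing a proof of the conjecture,
at least for odd $p$, through estimates for first cohomology groups. We
have not been able to consult that preprint. The proof below depends
neither on it nor on the special cases listed above. Apart from basic
group theory and group cohomology, it uses only the classification of
$2$-groups without a normal four-subgroup.
\end{Remark}

\begin{Notation}
We write $[x,y]=xyx^{-1}y^{-1}$. For a $p$-group $P$, we denote by
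$P^p$ the subgroup generated by the $p$-th powers, by $\Phi(P)$ the
Frattini subgroup, by $d(P)$ the minimal number of generators, and by
$\nu_P$ the sum in $kP$ of all elements of $P$. For a $kP$-module $M$,
we denote by $M^P$ the space of fixed points and by $h^i(P,M)$ the
dimension of $H^i(P,M)$. A {\it derivation} is a map $\delta : P\to M$
satisfying $\delta(gh)=\delta(g)+g\delta(h)$. It is {\it principal} if
it has the form $g\mapsto m-gm$ for some $m\in M$. The space of
derivations is $\Der(P,M)$. If a normal subgroup $B$ of $P$ acts
trivially on $M$, then we identify $\Der(P/B,M)$ with the space of
derivations vanishing on $B$. An elementary abelian normal subgroup is
written additively when it is viewed as a module.
\end{Notation}

\section{Background material}

General references for this section are \cite{Ben} and \cite{Bro}. Let
$P$ be a $p$-group. The algebra $kP$ is local and selfinjective, with
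socle $k\nu_P$. Thus the injective envelope of a $kP$-module $M$ is free
of rank $h^0(P,M)$, and an element $m\in M$ generates a submodule
isomorphic to $kP$ if and only if $\nu_Pm\neq 0$. If $I$ is free of rank
$r$ and $S$ is a subgroup of $P$, then $\dim I^S=r|P:S|$ and
$H^i(S,I)=0$ for $i>0$. If $S$ is normal, then $I^S$ is a free
$k[P/S]$-module.

Let $M$ be a $kP$-module with injective envelope $I$. Set $L=I/M$, and
let $I'$ be an injective envelope of $L$. For any subgroup $S$ of $P$
we have an exact sequence
\begin{equation} \label{shift}
0\to M^S\to I^S\to L^S\to H^1(S,M)\to 0
\end{equation}
and an isomorphism $H^1(S,L)\cong H^2(S,M)$. These are compatible with
restriction, and they are $P$-equivariant if $S$ is normal. Since
$M^P=I^P$, we have $L^P\cong H^1(P,M)$, and so $I'$ is free of rank
$h^1(P,M)$. In particular, if $H^1(P,M)=0$, then $L=0$. This is the
following well-known criterion from \cite{Ga1}.

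\begin{Lemma} \label{free}
If $H^1(P,M)=0$, then $M$ is a free $kP$-module.
\end{Lemma}

We set $\partial(P,M)=h^1(P,M)-h^0(P,M)$. The next lemma is an analogue
for modules of Schreier's bound on the number of generators of a
subgroup.

\begin{Lemma} \label{schreier}
For any subgroup $S$ of $P$ we have
$$\partial(S,M)\leq |P:S|\,\partial(P,M),$$
with equality if and only if $L^S=(I')^S$.
\end{Lemma}

\begin{proof}
By (\ref{shift}), the left side is $\dim L^S-\dim I^S$. The right side
is $\dim (I')^S-\dim I^S$, and $L^S\subseteq (I')^S$.
\end{proof}

\begin{Proposition} \label{balanced}
Let $M$ be a nonzero $kP$-module such that $\partial(P,M)\leq 0$. Let
$D$ be a nontrivial normal subgroup of $P$ which acts trivially on $M$.

\smallskip\noindent (i)
The group $D$ is cyclic, and $\partial(P,M)=0$.

\smallskip\noindent (ii)
The module $M$ can be generated by $h^0(P,M)$ elements, and
$h^2(P,M)\leq h^0(P,M)$.

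\smallskip\noindent (iii)
If the restriction map $H^1(P,M)\to H^1(D,M)$ is nonzero, then
$\dim M\geq |P:D|$.

\smallskip\noindent (iv)
If $u\in P\setminus D$ and $u^p\in D^p$, then $M$ is free as a module
for the subgroup $\langle uD\rangle$ of order $p$ of $P/D$.
\end{Proposition}

\begin{proof}
We have $H^1(D,M)=\Hom(D,M)$. Thus Lemma \ref{schreier} yields
$$0\leq (d(D)-1)\dim M=\partial(D,M)\leq |P:D|\,\partial(P,M)\leq 0 .$$
This proves (i), and shows that $L^D=(I')^D$. Since $D$ is cyclic and
nontrivial, each $H^i(D,k)$ has dimension $1$, so is a trivial
$kP$-module. Hence $H^i(D,M)\cong M$ as $kP$-modules for all $i\geq 0$.

Set $W=I'/L$. By (i), the free modules $I$ and $I'$ have the same rank,
so $\dim W=\dim M$. The connecting homomorphism maps $W^D$ onto
$H^1(D,L)\cong H^2(D,M)\cong M$. Comparing dimensions shows that
$W=W^D\cong M$. Thus $M$ is a quotient of $I'$, and
$H^2(P,M)\cong H^1(P,L)$ is a quotient of $W^P\cong M^P$. This proves
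(ii).

The $k[P/D]$-module $L^D=(I')^D$ is free, and hence
$L^P=\nu_{P/D}L^D$. By (\ref{shift}), the image of the restriction map
in (iii) is therefore $\nu_{P/D}H^1(D,M)\cong\nu_{P/D}M$. If this is
nonzero, then $M$ has a submodule isomorphic to $k[P/D]$, whence (iii).

For (iv), set $S=\langle u\rangle D$. Then $S/D^p=U\times D/D^p$, where
$U=\langle uD^p\rangle$ and both factors have order $p$. The K\"unneth
formula and the injectivity of inflation in degree $1$ give
$$h^1(U,M)+h^0(U,M)=h^1(S/D^p,M)\leq h^1(S,M).$$
By Lemma \ref{schreier} we have $h^1(S,M)\leq h^0(S,M)=h^0(U,M)$. Thus
$H^1(U,M)=0$, and (iv) follows from Lemma \ref{free}.
\end{proof}

\section{On derivations and group automorphisms}

Let $G$ be a $p$-group and $N$ an elementary abelian normal subgroup of
$G$. From now on we use the notation
$$Z=Z(G),\qquad C=C_G(N),\qquad Q=G/C .$$
Thus $Q$ acts faithfully on $N$, and $NZ\leq Z(C)$. For
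$\delta\in\Der(G,N)$ define $\alpha_\delta : G\to G$ by
$\alpha_\delta(g)=\delta(g)g$. This is an endomorphism of $G$ inducing
the identity on $G/N$. The following rules are classical.

\begin{Lemma} \label{compose}
Let $\delta\in\Der(G,N)$, and let $f$ be the restriction of $\delta$ to
$N$.

\smallskip\noindent (i)
The restriction of $\delta$ to $C$ is a $G$-equivariant group
homomorphism, which is zero if $\delta$ is principal. In particular,
$\delta$ vanishes on $\Phi(C)$, and $f\in\End_{kG}(N)$.

\smallskip\noindent (ii)
For $\delta'\in\Der(G,N)$ we have
$\alpha_\delta\circ\alpha_{\delta'}=
\alpha_{\delta+\delta'+f\circ\delta'}$.

\smallskip\noindent (iii)
If $\delta\neq 0$ and $f^{p-1}\circ\delta=0$, then $\alpha_\delta$ is an
automorphism of order $p$.
\end{Lemma}

\begin{proof}
Since $C$ acts trivially on $N$, derivations restrict to homomorphisms
on $C$, and principal derivations vanish on $C$. For $g\in G$ and
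$c\in C$ we have
$\delta(gcg^{-1})=\delta(g)+g\delta(c)+g\delta(g^{-1})=g\delta(c)$. This
shows (i). Applying $\alpha_\delta$ to $\delta'(g)g$ gives (ii). By
induction, the $j$-th power of $\alpha_\delta$ corresponds to the
derivation $\sum_{i=1}^j\binom{j}{i}f^{i-1}\circ\delta$. For $j=p$ this
is $f^{p-1}\circ\delta$, which proves (iii).
\end{proof}

We need two criteria for an endomorphism of $N$ to extend to a
derivation on $G$.

\begin{Lemma} \label{extend}
Let $f\in\End_{kG}(N)$.

\smallskip\noindent (i)
If $f$ is nilpotent and $h^2(G/N,N)\leq 1$, then $f$ extends to a
derivation $G\to N$.

\smallskip\noindent (ii)
Suppose that $N$ is a free $kQ$-module, that $\Phi(C)\leq Z$, and that
$f$ vanishes on $N^G$. Then $f$ extends to a derivation $G\to N$ which
vanishes on $Z$.
\end{Lemma}

\begin{proof}
Let $\epsilon\in H^2(G/N,N)$ be the class of the extension $G$. The five
term exact sequence contains the exact sequence
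$$H^1(G,N)\to\End_{kG}(N)\to H^2(G/N,N),$$
in which the first map is restriction and the second sends $f$ to
$f_*(\epsilon)$, up to sign. In the situation of (i), the map $f_*$ is a
nilpotent endomorphism of a space of dimension at most $1$, so is zero.
This proves (i).

In the situation of (ii), write $N=\bigoplus_{q\in Q}qU$ for a subspace
$U$, and let $\lambda : N\to N$ be the projection onto $U$. Then
$\sum_{q\in Q}q\lambda q^{-1}=\Id_N$. The map $\lambda\circ f$ vanishes
on $N\cap Z=N^G$, and $C/Z$ is elementary abelian. Hence
$\lambda\circ f$ extends to a homomorphism $\varphi : C\to N$ vanishing
on $Z$. Let $\delta$ be a derivation representing the corestriction to
$G$ of $\varphi\in H^1(C,N)$. By \cite[III.9.5]{Bro}, for $c\in C$ we
have $\delta(c)=\sum_g g\varphi(g^{-1}cg)$, where $g$ runs over a set of
representatives of $G/C$. Thus $\delta$ vanishes on $Z$, and its
restriction to $N$ is $\sum_{q\in Q}q\lambda fq^{-1}=f$.
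\end{proof}

\section{Inner automorphisms and Bockstein homomorphisms}

Assume in addition that $N$ is maximal among the elementary abelian
normal subgroups of $G$. Then $N$ contains all elements of order $p$ in
$Z$. We set
$$r=\dim N^G=d(Z),\qquad X=\{x\in C\ |\ [x,G]\leq N\}.$$
The group $G/N$ acts by conjugation on the central extension
$$1\to N\to C\to C/N\to 1 .$$
Its fixed points in $C$ and $C/N$ are $Z$ and $X/N$, respectively. For
$x\in X$ define $\delta_x\in\Der(G/N,N)$ by $\delta_x(g)=[x,g]$. Up to
sign, the connecting homomorphism $X/N\to H^1(G/N,N)$ sends $xN$ to the
class of $\delta_x$. We call it the Bockstein homomorphism; it is the
usual one if $C$ is a free $\mathbb{Z}/p^2\mathbb{Z}$-module. The next
statement is a counterpart for groups of \cite[Proposition 3.2]{Lin},
without a hypothesis on lifting central elements.

\begin{Proposition} \label{bockstein}
Let $B$ be a normal subgroup of $G$ with $N\leq B\leq C$. The maps
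$x\mapsto\delta_x$ and $\delta\mapsto\alpha_\delta$ induce an exact
sequence of groups
$$1\to C_X(B)/NZ\to H^1(G/B,N)\to\Out(G).$$
In particular, $X/NZ$ is elementary abelian.
\end{Proposition}

\begin{proof}
By Lemma \ref{compose}, the map $\delta\mapsto\alpha_\delta$ is an
injective homomorphism $\Der(G/B,N)\to\Aut(G)$. Its image consists of
the automorphisms which induce the identity on $B$ and on $G/N$.
Conjugation by $x\in G$ belongs to this image if and only if
$x\in C_X(B)$, and it is then equal to $\alpha_{\delta_x}$. The
principal derivations are the $\delta_y$ with $y\in N$. Hence $\delta_x$
is principal if and only if $x\in NZ$. For the last statement take
$B=N$.
\end{proof}

\begin{Proposition} \label{power}
The assignment $x\mapsto x^p$ induces a map $\theta : X/NZ\to Z/Z^p$
which sends nontrivial elements to nontrivial elements. Let $B$ be a
subgroup with $NZ\leq B\leq X$. If $p$ is odd or $B$ is abelian, then
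$\theta$ is an injective homomorphism on $B/NZ$. In that case
$d(B/NZ)\leq r$, and if equality holds, then $Z\leq B^p$.
\end{Proposition}

\begin{proof}
For $x\in X$ we have $\delta_{x^p}=p\delta_x=0$, so $x^p\in Z$. For
$y\in N$ and $z\in Z$ we have $(xyz)^p=x^pz^p$. Thus $\theta$ is well
defined. Suppose that $x^p=z^p$ for some $z\in Z$. Then
$\langle xz^{-1}\rangle N$ is elementary abelian, and it is normal in
$G$ because $[x,G]\leq N$. The maximality of $N$ implies that $x\in NZ$.

Since $[X,X]\leq N\leq Z(X)$, we have
$(xy)^p=x^py^p[y,x]^{p(p-1)/2}$ for $x,y\in X$. The last factor is
trivial if $p$ is odd or if $x$ and $y$ commute. This shows that
$\theta$ is an injective homomorphism on $B/NZ$ in the cases stated. If
$d(B/NZ)=r$, then it is also surjective, and so $Z\leq B^pZ^p=B^p$.
\end{proof}

\begin{Theorem} \label{three}
Let $G$ be a nonabelian $p$-group, and keep the notation above. Suppose
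that $\alpha_\delta$ is inner for every $\delta\in\Der(G/NZ,N)$. Then
one of the following holds.

\smallskip\noindent (a)
The $kQ$-module $N$ is free, and $C=NZ$.

\smallskip\noindent (b)
We have $p=2$ and $N\cong kQ$. The group $C=X$ is nonabelian, $C/N$ is a
four-group, $Z$ has order $2$, and the square of every element of
$C\setminus N$ generates $Z$.

\smallskip\noindent (c)
The group $C$ is abelian, $C/N$ is cyclic and nontrivial, $Z\leq C^p$,
and $X\neq NZ$. We have $h^0(G/N,N)=h^1(G/N,N)=1$, and the $kQ$-module
$N$ is not free.
\end{Theorem}

\begin{proof}
Let $B$ be a normal subgroup of $G$ such that $N\leq B\leq C$ and
$Z\leq B\Phi(C)$. By Lemma \ref{compose} (i) we have
$\Der(G/B,N)\subseteq\Der(G/NZ,N)$. For any such $B$, the hypothesis and
Proposition \ref{bockstein} therefore yield
\begin{equation} \label{allinner}
H^1(G/B,N)\cong C_X(B)/NZ .
\end{equation}
If $C=NZ$, then (\ref{allinner}) gives $H^1(Q,N)=0$, and (a) holds by
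Lemma \ref{free}. Assume from now on that $C\neq NZ$.

Suppose first that $p$ is odd or that $X$ is abelian. By
(\ref{allinner}) and Proposition \ref{power} we have
$h^1(G/NZ,N)=d(X/NZ)\leq r$. Apply Proposition \ref{balanced} (i) with
$P=G/NZ$ and $D=C/NZ$. It shows that $C/NZ$ is cyclic, so that $C$ is
abelian, and that $d(X/NZ)=r$, so that $Z\leq C^p=\Phi(C)$. It follows
that $C/N$ is cyclic. As $N$ has exponent $p$, the group $C^p$ is cyclic
too, and hence $r=1$. We can now use (\ref{allinner}) with $B=N$ and
with $B=C$, and obtain $h^1(G/N,N)=h^1(Q,N)=d(X/NZ)=1$. Thus (c) holds.

Suppose next that $p=2$ and that $X$ is nonabelian. Let $B$ be a maximal
abelian subgroup of $X$. Then $NZ\leq B=C_X(B)\neq X$, and $B$ is normal
in $G$ since $[B,G]\leq N$. By (\ref{allinner}) and Proposition
\ref{power} we have $h^1(G/B,N)=d(B/NZ)\leq r$. Apply Proposition
\ref{balanced} (i) with $P=G/B$ and $D=C/B$. It shows that $C/B$ is
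cyclic and that $d(B/NZ)=r$, whence $Z\leq\Phi(C)$. The group $X/B$ is
nontrivial, cyclic and elementary abelian, so has order $2$. If $X$ were
a proper subgroup of $C$, we would have $X\leq B\Phi(C)$. For $b\in B$,
the derivation $\delta_b$ vanishes on $B\Phi(C)$, and so $X$ would
centralise $B$. This is not the case. Therefore $X=C$.

There is $b\in B$ such that $\delta_b$ is nonzero on $C$. By Proposition
\ref{balanced} (iii), this implies $\dim N\geq |Q|$. On the other hand,
(\ref{allinner}) applies to the subgroup $N$ and gives
$h^1(G/N,N)=d(C/NZ)=r+1$. By Lemma \ref{schreier} we get
$$r\dim N\leq (d(C/N)-1)\dim N\leq |Q|\,\partial(G/N,N)=|Q| .$$
Hence $r=1$ and $\dim N=|Q|$. Thus $N$ is equal to its injective
envelope $kQ$. Moreover, $Z$ is cyclic and $C/NZ$ is a four-group. The
map $\theta$ sends all three nontrivial elements of $C/NZ$ to the
nontrivial element of $Z/Z^2$, so it is not a homomorphism. Consequently
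there are $x,y\in C$ with $[y,x]\in Z\setminus Z^2$. This commutator
lies in $N$, so has order $2$. It follows that $Z$ has order $2$. In
particular $Z\leq N$, and (b) holds.
\end{proof}

\section{Noninner automorphisms of order $p$} \label{construct}

We keep the notation of the previous section and assume that $G$ is
nonabelian. Cases (a), (b), (c) refer to Theorem \ref{three}. The
automorphisms constructed below are no longer required to be the
identity on $N$. We begin with the two cases in which $N$ is free.

\begin{Proposition} \label{freelarge}
Suppose that (a) or (b) holds and that $|Q|>2$. Then $G$ has a noninner
automorphism of order $p$ which induces the identity on $Z$ and on
$G/N$.
\end{Proposition}

\begin{proof}
In both cases $\Phi(C)\leq Z$, and we may identify $N$ with $(kQ)^r$.
Let $u\in Q$ have order $p$, and let $\tau\in kQ$ be the sum of a set of
representatives of the cosets $\langle u\rangle q$ in $Q$. Then
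$\nu_Q=\xi\xi'$, where $\xi=u-1$ and $\xi'=(u-1)^{p-2}\tau$. Since
$|Q|>2$, both factors lie in the augmentation ideal. Let $f$ and $f'$ be
the endomorphisms of $N$ given by right multiplication with $\xi$ and
$\xi'$. As $f$ vanishes on $N^G$, Lemma \ref{extend} (ii) shows that $f$
extends to a derivation $\delta_0$ vanishing on $Z$. The derivation
$\delta=f'\circ\delta_0$ vanishes on $Z$ and acts on $N$ as
multiplication by $\nu_Q$. Its values are annihilated by $\nu_Q$. By
Lemma \ref{compose} (iii), $\alpha_\delta$ is an automorphism of order
$p$. It acts on the free module $N$ as $1+\nu_Q$. This element of $kQ$
does not belong to $Q$, because $|Q|>2$. Hence $\alpha_\delta$ is not
inner.
\end{proof}

\begin{Proposition} \label{freesmall}
Suppose that (a) or (b) holds and that $|Q|\leq 2$. Then $p=2$, and $G$
has a noninner automorphism of order $2$ which is the identity on $Z$.
\end{Proposition}

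\begin{proof}
In case (a) the group $C$ is abelian, so $Q\neq 1$. Thus $p=2$ in both
cases. We first note that the conclusion holds if $G$ is extraspecial.
Indeed, then $G=EC_G(E)$ for a dihedral or quaternion subgroup $E$ of
order $8$ with centre $Z$. The group $E$ has an automorphism of order
$2$ which exchanges two generators. Its extension to $G$ by the identity
on $C_G(E)$ is nontrivial on the abelian group $G/Z$, so is not inner.

Suppose that (a) holds, and let $g\in G\setminus C$. Then $g^2\in Z$ and
$[G,G]=(g-1)N=N^G\leq Z$. Hence $G/Z$ is elementary abelian. If
$r\geq 2$, choose a homomorphism $\delta : G/Z\to N^G$ whose restriction
to $N$ has rank $1$. Then $\alpha_\delta$ has order $2$, and it is not
inner because $g-1$ has rank $r$ on $N$. Let $r=1$. Then $Z$ is cyclic
and $N=\langle e,z\rangle$, where $z=[g,e]$ is the involution in $Z$. If
$|Z|=2$, then $G$ is extraspecial. Otherwise there is $\zeta\in Z$ with
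$\zeta^2=z$. The group $G$ is generated by its central subgroup $Z$
together with $e$ and $g$, subject to the relations which specify $e^2$,
$g^2$ and $[g,e]$ in $Z$. We have $(ez)^2=1$, $(\zeta eg)^2=g^2$ and
$[\zeta eg,ez]=z$. Thus there is an endomorphism of $G$ which is the
identity on $Z$ and sends $e$ to $ez$ and $g$ to $\zeta eg$. Its square
is the identity, and it is nontrivial on $G/Z$, so is not inner.

Suppose that (b) holds, and write $Z=\langle z\rangle$. If $Q=1$, then
$G$ is quaternion of order $8$. Let $|Q|=2$, so that $|N|=4$ and
$|G|=32$. The group $G/N$ is abelian, since $C/N$ is a central subgroup
of index $2$. Let $g\in G\setminus C$. For $y\in C$ we have
$\delta_y(g^2)=(1+g)\delta_y(g)$. If $g^2\in N$, it follows that
$\delta_y(g)\in N^G=Z$ for all $y\in C$. Then $[G,G]=Z$, and $G$ is
extraspecial. If $g^2\notin N$, choose
$y\in C\setminus\langle g^2\rangle N$ and set $e=[y,g]\in N$. Since $C$
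is nonabelian, we have $(1+g)e=[y,g^2]=z$. Thus $g$ and $y$ generate $G$
and satisfy
$$g^8=1,\qquad y^2=g^4,\qquad e^2=[y,e]=1,\qquad [g,e]=g^4 .$$
These are defining relations: in the group which they define,
$\langle e,g^4\rangle$ is a normal subgroup of order at most $4$ with
abelian quotient of order at most $8$. The same argument applies to the
pair $g^{-1}$, $y$. Hence $G$ has an automorphism of order $2$ which
inverts $g$ and fixes $y$. It fixes $z$, and it is not inner because it
is nontrivial on $G/N$.
\end{proof}

In case (c) we look for an automorphism which acts on $N$ as a
transvection.

\begin{Lemma} \label{transvection}
Suppose that (c) holds.

\smallskip\noindent (i)
The $kQ$-module $N$ has a unique maximal submodule $R$ and a unique
minimal submodule $N^G$. We have $2\leq\dim N<|Q|$, and if $p=2$, then
$\dim N\geq 3$.

\smallskip\noindent (ii)
Let $f\in\End_{kG}(N)$ have kernel $R$ and image $N^G$. Then $f^2=0$,
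and $f$ extends to a derivation $G\to N$. Every derivation $G\to N$
vanishes on $Z$.

\smallskip\noindent (iii)
If $x\in G\setminus C$ and $x^p\in C^pN$, then $N$ is a free
$k\langle xC\rangle$-module.

\smallskip\noindent (iv)
An automorphism of $G$ of order $p$ which acts on $N$ as $\Id_N+f$ is
not inner.
\end{Lemma}

\begin{proof}
Proposition \ref{balanced} applies with $P=G/N$, $D=C/N$ and $M=N$. It
shows that $N$ is generated by one element, that $h^2(G/N,N)\leq 1$, and
that (iii) holds. Since $N$ is not free, it is a proper quotient of
$kQ$. Since $C$ is abelian, we have $Q\neq 1$, so $\dim N\geq 2$. A
faithful module of dimension $2$ for a nontrivial $2$-group is free.
This proves (i).

The modules $N/R$ and $N^G$ are trivial of dimension $1$, so an
endomorphism $f$ as in (ii) exists. By (i) we have $N^G\subseteq R$,
whence $f^2=0$. Lemma \ref{extend} (i) shows that $f$ extends to a
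derivation. Derivations vanish on $Z$ because $Z\leq C^p$. This proves
(ii).

Suppose that conjugation by $x$ has order $p$ and acts on $N$ as
$\Id_N+f$. Then $x\notin C$ and $x^p\in Z\leq C^p$. By (iii), the rank
of $x-1$ on $N$ is $\frac{p-1}{p}\dim N$, and $p$ divides $\dim N$. As
$f$ has rank $1$, this forces $p=\dim N=2$, contrary to (i).
\end{proof}

For odd $p$, any derivation extending $f$ will yield an automorphism of
order $p$. For $p=2$ it might yield an automorphism of order $4$, and we
distinguish two cases.

\begin{Proposition} \label{fourgroup}
Suppose that (c) holds, that $p=2$, and that $G/N$ has a normal
four-subgroup. Then $G$ has an automorphism of order $2$ which is the
identity on $Z$ and acts on $N$ as $\Id_N+f$.
\end{Proposition}

\begin{proof}
Let $V$ be a normal four-subgroup of $G/N$. It meets the cyclic group
$C/N$ in a subgroup of order at most $2$. If the intersection is
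trivial, let $v$ be an involution in $V\cap Z(G/N)$. Otherwise let $v$
be one of the two elements of $V$ outside $C/N$. In either case $v$ has
at most two conjugates in $G/N$, and its image in $Q$ is a central
involution. By Lemma \ref{transvection} (iii), $N$ is a free
$k\langle v\rangle$-module, so that $H^i(\langle v\rangle,N)=0$ for
$i=1,2$. Hence $v$ lifts to an involution $w\in G$, and all such lifts
are conjugate under $N$. It follows that the inverse image $S$ in $G$ of
$C_{G/N}(v)$ is equal to $NC_G(w)$. It has index at most $2$ in $G$. The
subspace $N_1=C_N(w)$ is a $kG$-submodule of $N$ of dimension
$\frac12\dim N$, and so $N^G\subseteq N_1\subseteq R$.

Let $\delta$ be a derivation extending $f$. After adding a principal
derivation, we may assume that $\delta(w)=0$. For $h\in C_G(w)$ we then
have $\delta(h)=\delta(hw)=\delta(wh)=w\delta(h)$, so
$\delta(h)\in N_1$. Since also $\delta(N)=N^G\subseteq N_1$, the
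derivation $\bar\delta : G\to N/N_1$ induced by $\delta$ vanishes on the
normal subgroup $S$. Thus $\bar\delta$ is a derivation of $G/S$ with
values in $(N/N_1)^S$.

If $(N/N_1)^S$ is a proper submodule of $N/N_1$, then it is contained in
$R/N_1$. Otherwise $N/N_1$ is a quotient of $k[G/S]$ of dimension
$\frac12\dim N>1$, and hence is isomorphic to $k[G/S]$. Then
$\bar\delta$ is principal, and again its values lie in $R/N_1$. In both
cases $f\circ\delta=0$. By Lemmas \ref{compose} (iii) and
\ref{transvection} (ii), $\alpha_\delta$ has the required properties.
\end{proof}

\begin{Proposition} \label{maxclass}
Suppose that (c) holds, that $p=2$, and that $G/N$ has no normal
four-subgroup. Then $G$ has an automorphism of order $2$ which is the
identity on $Z$ and acts on $N$ as $\Id_N+f$.
\end{Proposition}

\begin{proof}
A $2$-group without a normal four-subgroup is cyclic, dihedral,
semidihedral or generalised quaternion \cite[Theorem 5.4.10]{Gor}. If
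$G=\langle g\rangle N$ for some $g$, then $\langle g\rangle\cap C$ is
central in $G$, so $C=NZ$, contrary to $X\neq NZ$. Thus $G/N$ is not
cyclic. Its centre has order $2$, so is contained in $C/N$ and is equal
to $X/N$. Since $X\neq NZ$, we get $Z\leq N$. Hence
$Z=N^G=\langle z\rangle$ has order $2$. The group $X$ is abelian, and by
Proposition \ref{power} every element of $X\setminus N$ has square $z$.
We write $X$ multiplicatively.

The group $G/X$ is dihedral of order $2t$, where $4t=|G/N|$. We have
$t\geq 4$. For otherwise $Q$ would be a quotient of a four-group, and
Lemma \ref{transvection} (i) would force $Q$ to be a four-group and
$N\cong kQ/k\nu_Q$. The socle of this module has dimension $2$, which is
impossible.

Choose $s\in G$ whose image in $G/N$ has order $2t$, and write
$s=w_1w_2$ with $w_1,w_2\notin\langle s\rangle N$. Then $w_1^2$ and
$w_2^2$ lie in $X$, and $b=s^t$ lies in $X\setminus N$. Define a
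$G$-equivariant endomorphism $\rho$ of $X$ by
$\rho(y)=\prod_{j=0}^{t-1}s^jys^{-j}$. For $y\in X$ we have
\begin{equation} \label{norm}
(ys)^t=\rho(y)\,b,\qquad (ys^{-1})^t=\rho(y)\,b^{-1}.
\end{equation}
Since $4$ divides $t$, we have $\rho(b)=b^t=1$. Since
$\dim N<|Q|\leq|G/X|$, the element $\nu_{G/X}$ annihilates $N$. This
means that $\rho(N)$ is centralised by $w_1$. It is also centralised by
$s$ and by $X$, so is contained in $Z$. Thus $\rho$ maps
$X=\langle b\rangle N$ into $Z$.

We have $w_1^{-1}sw_1=w_2w_1=w_2^2\,(s^{-1}w_1^2s)\,s^{-1}$. By
(\ref{norm}), it follows that
$$w_1^{-1}bw_1=\rho(w_1^2)\rho(w_2^2)\,b^{-1}.$$
The right side is $b^{-1}$ or $zb^{-1}=b$. It cannot be $b$, because $b$
commutes with $s$ and $X$ and is not central in $G$. Therefore
$\langle b\rangle$ is normal in $G$, and
\begin{equation} \label{parity}
\rho(w_1^2)\rho(w_2^2)=1 .
\end{equation}
As $\langle b\rangle\cap N=Z$ lies in the kernel of $f$, we can extend
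$f$ to a $G$-equivariant homomorphism $F : X\to Z$ with $F(b)=1$. Since
$R$ is the only maximal submodule of $N$, the restriction of $\rho$ to
$N$ is either trivial or equal to $f$. Thus $\rho$ is either trivial or
equal to $F$.

For $i=1,2$ set $y_i=w_i^2$ if $F(w_i^2)=z$, and $y_i=1$ otherwise. We
claim that
\begin{equation} \label{squares}
y_i^2=F(y_i)=F(w_i^2).
\end{equation}
This is clear if $F(w_i^2)=1$ or if $w_i^2\notin N$. So it suffices to
show that $w_i^2\in N$ implies $F(w_i^2)=1$. If $w_i^2\in N$, then
$w_iN$ is an involution outside $X/N$, and hence outside the cyclic
group $C/N$. By Lemma \ref{transvection} (iii), we then have
$w_i^2\in C_N(w_i)=[w_i,N]\leq R$, as required. It follows from
(\ref{squares}) that $\rho(y_i)=\rho(w_i^2)$.

The group $G$ is generated by $X$, $w_1$ and $w_2$, subject to the
relations of $X$, the relations giving the action of $w_1$ and $w_2$ on
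$X$, and the relations which specify $w_1^2$, $w_2^2$ and $(w_1w_2)^t$
in $X$. Set
$$\alpha(x)=F(x)x\quad (x\in X),\qquad
\alpha(w_i)=y_iw_i\quad (i=1,2).$$
The relations of the first two kinds are preserved, because $X$ is
abelian and $F$ is $G$-equivariant. By (\ref{squares}) we have
$(y_iw_i)^2=F(w_i^2)w_i^2$. By (\ref{norm}) and (\ref{parity}) we have
$$(y_1w_1y_2w_2)^t=\rho(y_1)\rho(y_2)\,b=b=F(b)b .$$
Thus $\alpha$ defines an endomorphism of $G$. Since $F(z)=1$, it is the
identity on $Z$, and its square is the identity on $X$. Finally,
$\alpha^2(w_i)=F(y_i)y_i^2w_i=w_i$ by (\ref{squares}). Hence $\alpha$ is
an automorphism of order $2$, and it acts on $N$ as $\Id_N+f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $N$ be maximal among the elementary abelian normal subgroups of $G$.
For every nonzero $\delta\in\Der(G/NZ,N)$, the automorphism
$\alpha_\delta$ has order $p$ and induces the identity on $Z$ and on
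$G/N$. We may therefore assume that all these automorphisms are inner,
so that Theorem \ref{three} applies. In cases (a) and (b), the result
follows from Propositions \ref{freelarge} and \ref{freesmall}, the
second of which is needed only for $p=2$.

Suppose that (c) holds. If $p$ is odd, let $\delta$ be a derivation
extending the endomorphism $f$ in Lemma \ref{transvection} (ii). Then
$f^{p-1}=0$. Thus $\alpha_\delta$ has order $p$ by Lemma \ref{compose}
(iii), and it induces the identity on $Z$ and on $G/N$. If $p=2$, then
Propositions \ref{fourgroup} and \ref{maxclass} provide an automorphism
of order $2$ which is the identity on $Z$. In each case the automorphism
acts on $N$ as $\Id_N+f$, and so it is not inner by Lemma
\ref{transvection} (iv).
\end{proof}

\section{Examples}

All three cases of Theorem \ref{three} occur. The first two examples
also show the limits of the second statement in Theorem \ref{main}.

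\begin{Example}
Let $p$ be odd, let $G=C_p\wr C_p$, and let $N$ be the base group. Then
$N=C$ is a free $kQ$-module, so $H^1(G/N,N)=0$, and case (a) holds.
Every automorphism which induces the identity on both $N$ and $G/N$ is
inner. Thus the automorphism in the second statement of Theorem
\ref{main} cannot always be chosen to be the identity on $N$.
\end{Example}

\begin{Example}
Let $G$ be the quaternion group of order $8$. Then $N=Z$, and case (b)
holds. The four automorphisms which induce the identity on $G/N$ are all
inner. Thus the second statement of Theorem \ref{main} does not extend
to $p=2$.
\end{Example}

\begin{Example}
Let $p=2$, and let $D$ be a dihedral group of order $32$, generated by
involutions $u_1$ and $u_2$. Let $N$ have basis $e_0,e_1,e_2,e_3$, and
let the generators act by
$$(u_1-1)e_0=e_3,\quad (u_1-1)e_1=e_2,\quad
(u_2-1)e_0=e_1,\quad (u_2-1)e_2=e_3,$$
each generator fixing the two remaining basis vectors. Then $s=u_1u_2$
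acts as a single Jordan block, of order $4$, so this defines an action
of $D$ with kernel $\langle s^4\rangle$. Let $G$ be the quotient of
$N\rtimes D$ obtained by identifying the central involutions $e_3$ and
$s^8$. It has order $256$. The group $C=\langle s^4\rangle N$ has no
involutions outside $N$, so $N$ is maximal among the elementary abelian
normal subgroups. No $y\in N$ satisfies $(u_1-1)y=(u_2-1)y=e_3$, and
hence $Z=\langle e_3\rangle$. Moreover, $X=C$.

A derivation $\delta\in\Der(G/N,N)$ is determined by the two values
$\delta(u_i)\in C_N(u_i)$, so there are at most $16=|X/Z|$ of them. Thus
all the automorphisms $\alpha_\delta$ are inner, and case (c) holds. The
automorphism which fixes $D$, $e_1$, $e_2$, $e_3$ and sends $e_0$ to
$e_0+e_3$ has order $2$, and by Lemma \ref{transvection} (iv) it is not
inner.
\end{Example}

\end{document}
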